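\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{The contact problem with slip for bodies of arbitrary shape\\ in a 3D Navier--Stokes flow}
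\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth rigid body moves under gravity in a bounded container of viscous incompressible fluid, with Navier slip on both solid boundaries. Without any symmetry or smallness assumption, we prove that a weak solution can avoid collision only by approaching contact positions in which the body osculates the wall or seals off a pocket of fluid. In a generic container, every weak solution therefore collides in finite time. The criterion is sharp: for axisymmetric motions, each of the two degeneracies prevents collision.
\end{abstract}

\section{Introduction}

Whether a body falling in a viscous fluid ever reaches the wall depends on the boundary conditions. Without slip, a disk or a ball does not reach a flat wall \cite{H07,HT09}; contact has been obtained for rough bodies \cite{GH10} and in special geometries \cite{HT10}. With slip, the Stokes drag on a sphere at distance $h$ from a plane is only of order $|\ln h|$ \cite{Ho,GH12}. G\'erard-Varet, Hillairet and Wang \cite{GHW} proved that collision then occurs for the full Navier--Stokes system, for a ball moving along a vertical axis towards a flat part of a convex container. We remove these restrictions and identify the geometric obstructions to collision.

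\medskip
Let $S_0\Subset\Omega$ be bounded $C^\infty$ domains of $\R^3$, with $\pa S_0$ connected, and let $\Gamma=\pa\Omega$. For a rigid displacement $q\in SE(3)$, set $S_q=q(S_0)$ and $F_q=\Omega\setminus\overline{S_q}$. The body is homogeneous, with density $\rho_S$. At time $t$ it occupies $S(t)=S_{q(t)}$ and has rigid velocity field $u_S$. In $F(t)=F_{q(t)}$ the fluid obeys
\begin{equation}\label{NS}
\rho_F(\pa_tu+u\cdot\na u)-\mu\Delta u+\na p=-\rho_Fg e_3,\qquad \dv u=0 .
\end{equation}
The body follows Newton's laws under gravity and the stress $2\mu D(u)-pI$. With $n$ the outer normal of $F(t)$, the boundary conditions are
\begin{equation}\label{BC}
\begin{aligned}
(u-u_S)\cdot n&=0,& (u-u_S)\times n&=-2\beta_S(D(u)n)\times n&&\text{on }\pa S(t),\\
u\cdot n&=0,& u\times n&=-2\beta_\Omega(D(u)n)\times n&&\text{on }\Gamma .
\end{aligned}
\end{equation}
The constants $\rho_S,\rho_F,\mu,g,\beta_S,\beta_\Omega$ are positive, and $E_0$ denotes the initial kinetic energy. Weak solutions exist up to collision \cite{GH14}. We call a solution on $[0,T)$ \emph{maximal} if either $T=\infty$ or $\operatorname{dist}(S(t),\Gamma)\to0$ as $t\to T$.

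\medskip
To our knowledge, the collision results for rigid bodies that followed \cite{GHW} still prescribe the geometry of the contact through symmetry. This is the case for Tresca conditions \cite{HT21} and for compressible fluids \cite{JNOR}; see the survey \cite{O}. In two dimensions, Wang \cite{W} studied the role of curvature under slip, and Tawri and Ward \cite{TW} obtained contact in an elastic channel. The observation that a flat enough contact cannot be reached with finite dissipation goes back to Starovoitov \cite{St}.

\medskip
The \emph{configurations} are the elements of the compact set $\cQ=\{q:S_q\subset\Omega\}$. The contact set of $q\in\cQ$ is $K_q=\pa S_q\cap\Gamma$, and $\cQ^\circ=\{q\in\cQ:K_q=\emptyset\}$.

\begin{definition}
A configuration $q$ is \emph{regular} if the following conditions hold, and \emph{singular} otherwise.
\begin{enumerate}
\item[R1.] \emph{No osculation:} at each point of $K_q$, the second fundamental forms of $\pa S_q$ and $\Gamma$, taken with the same normal, are not equal.
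\item[R2.] \emph{No sealing:} $F_q$ is connected.
\end{enumerate}
\end{definition}

Condition R1 only asks the curvatures to differ in one direction. The contact set may thus be infinite or contain curves, as for a torus lying on a flat floor.

\begin{theorem}[General motions]\label{thm1}
Assume $\rho_S\ne\rho_F$, and consider any weak solution on $[0,T)$.
\begin{enumerate}
\item[(i)] If $q(t)$ stays in a compact set $\cK$ of regular configurations, then $T\le C(1+E_0)$, where $C$ depends only on $\cK$, $S_0$, $\Omega$ and the physical constants.
\item[(ii)] If $T=\infty$, every limit point of $q(t)$ as $t\to\infty$ is singular.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Assume $\rho_S\neq\rho_F$. Every maximal weak solution ends in a collision at a time $T\le C(1+E_0)$ in each of the following cases:
\begin{enumerate}
\item[(a)] all principal curvatures of $\pa S_0$ exceed all those of $\Gamma$ (balls having positive curvature);
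\item[(b)] $S_0$ is arbitrary and $\Gamma$ belongs to a residual set of smooth embeddings, depending on $S_0$.
\end{enumerate}
\end{corollary}

Theorem \ref{thm1}(i) contains \cite[Theorem 1.1]{GHW}. The next result shows that neither R1 nor R2 can be dropped.

\begin{theorem}[Axisymmetric motions]\label{thm2}
Let $\overline\Omega$ and $\overline{S_*}$ be diffeomorphic to closed balls and invariant under rotations about the vertical axis. Suppose that $S_*\subset\Omega$ touches $\Gamma$ and that $S_*+he_3\Subset\Omega$ for $0<h\le h_M$. Let $\rho_S\ne\rho_F$, and consider a maximal weak solution with $S(t)=S_*+h(t)e_3$, $0<h(t)\le h_M$. Then $T<\infty$ if and only if $\pa S_*\cap\Gamma$ is a single point at which the curvatures of the two surfaces differ.
\end{theorem}

As explained in \cite[Section 1]{GHW}, such motions arise from axisymmetric data of small energy when $\rho_S>\rho_F$. For example, a ball falling along the axis of a conical cup never touches it, despite slip. Neither does a body with profile $x_3=(x_1^2+x_2^2)^2$ falling along its axis onto a flat floor. Without symmetry, we do not claim that singular configurations are unreachable. We do not treat the mixed case of \cite{GHW}.

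\medskip
The proof follows the strategy of \cite{H07,GHW}: we test the momentum equation with a field equal to $e_3$ in the body, and show that the viscous term is the time derivative of a bounded quantity, up to errors controlled by the dissipation. Here the gap $H$ between body and wall changes shape with time, and may have arbitrarily many nearly degenerate minima. Averaging across the gap leads to a viscous shallow-water operator with friction (compare \cite{M}). We apply it to a multiple of $\na\ln H$, a multiplier familiar from the Bresch--Desjardins entropy \cite{BD}. One term of the result is not a pressure gradient. It is square integrable except near certain deep minima of $H$, which we count by an argument in the spirit of Fefferman and Phong \cite{FP}. At each of them we remove it with a self-similar corrector, estimated uniformly as the Hessian degenerates.

Section \ref{s2} recalls the notion of weak solution. Sections \ref{s3} and \ref{s4} prove the two theorems. The estimates on the correctors are in Appendix \ref{app}.

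\section{Weak solutions}\label{s2}

For $q\in\cQ^\circ$, let $\cV_q$ be the space of pairs $(v,v_S)$ with $v\in H^1(F_q)$ divergence free, $v_S$ rigid, $v\cdot n=0$ on $\Gamma$ and $(v-v_S)\cdot n=0$ on $\pa S_q$. Set
$$
a(v,\varphi)=2\int_{F_q}D(v):D(\varphi)+\frac1{\beta_\Omega}\int_\Gamma v\cdot\varphi+\frac1{\beta_S}\int_{\pa S_q}(v-v_S)\cdot(\varphi-\varphi_S).
$$
We use the following properties of the weak solutions of \cite{GH14,GHW}. The path $q:[0,T)\to\cQ^\circ$ is Lipschitz, and $(u,u_S)\in\cV_{q(t)}$ for a.e.\ $t$. The potential energy is bounded, so the energy inequality gives, with $\cD(t)=a(u,u)$,
\begin{equation}\label{energy}
\operatorname*{ess\,sup}_{t<T}\big(\|u\|^2_{L^2(F(t))}+|u_S|^2\big)+\int_0^T\cD\le C(1+E_0).
\end{equation}
Here $|u_S|$ is any norm on rigid fields; it is comparable to $|\dot q|$.

Test functions must follow the body, whose path is only Lipschitz. As in \cite[Section 3]{GHW}, the momentum equation is therefore understood to hold for test functions $\zeta(t)\varphi_{q(t)}$, with $\zeta\in C_c^\infty(0,T)$ and $\varphi_q\in\cV_q$ smooth in $(q,X)$ up to the boundary of $F_q$. A dot will denote the derivative along the path $q(t)$ at a fixed point of space. If the solid part of $\varphi=\varphi_q$ is $e_3$, the equation reads, in the sense of distributions,
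\begin{equation}\label{mom}
\frac{d\Pi}{dt}+\mu\,a(u,\varphi)=\rho_F\int_{F(t)}\big(u\cdot\dot\varphi+u\otimes u:\na\varphi\big)-g(\rho_S-\rho_F)|S_0|,
\end{equation}
where $\Pi=\rho_F\int_{F(t)}u\cdot\varphi+\rho_S\int_{S(t)}u_S\cdot e_3$.

\begin{lemma}\label{korn}
Uniformly in $q\in\cQ^\circ$ and $(v,v_S)\in\cV_q$,
$$|v_S|+\|v\|_{L^2(\pa F_q)}+\|v\|_{H^1(F_q)}\le C\,a(v,v)^{1/2}.$$
\end{lemma}

\begin{proof}
By density we may take $v$ smooth, and we normalize $a(v,v)=1$. Extend $v$ by $v_S$ in $S_q$ and by $0$ outside $\Omega$. For each $i$, the distribution $\pa_iv_i$ is a measure of bounded mass: it consists of $D(v)_{ii}$ in $F_q$ and of the jumps across $\pa F_q$. Hence the extension is bounded in $L^1$. This bounds $|v_S|$, and then $\|v\|_{L^2(\pa F_q)}$. Integrating $\pa_i(X_iv_i^2)$ over $F_q$ bounds $\|v\|_{L^2(F_q)}$. Finally,
$$2\|D(v)\|_{L^2}^2=\|\na v\|_{L^2}^2+\int_{\pa F_q}(v\cdot\na v)\cdot n .$$
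For a tangent field $w$, one has $(w\cdot\na w)\cdot n=-(w\cdot\na n)\cdot w$. Use this with $w=v$ on $\Gamma$ and $w=v-v_S$ on $\pa S_q$. On $\pa S_q$, the fields $v_S\cdot\na w$ and $w\cdot\na v_S$ have the same flux, since they differ by a curl. So the boundary integral is bounded.
\end{proof}

\section{Proof of collision}\label{s3}

\subsection{The weak formulation in the gap}\label{s31}

Fix a configuration $q_*$ with $K=K_{q_*}\ne\emptyset$. Near $\Gamma$ we use coordinates $(x,z)\in\Gamma\times(-z_0,z_0)$, obtained by reparametrizing the inward normal lines so that the volume element is exactly $d\sigma\,dz$. The Euclidean metric is the product metric up to a smooth $O(z)$ term. A field has components $(v_\Gamma,v_z)$, and $\dv v=\dv_\Gamma v_\Gamma+\pa_zv_z$. Operators acting on functions of $x$ alone are those of $\Gamma$.

There are neighborhoods $\cO\subset\Gamma$ of $K$ and $\cN$ of $q_*$ such that, above a neighborhood of $\overline\cO$, the body $S_q$ is given near $\Gamma$ by $z>H(q,x)$, with $H$ smooth in $(q,x)$. We shall shrink $\cO$ and $\cN$ finitely many times. \emph{All estimates are uniform in $q\in\cN\cap\cQ^\circ$.} For such $q$ we have $H>0$, and hence
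\begin{equation}\label{glaeser}
|\na H|\lesssim\sqrt H\quad\text{on }\cO .
\end{equation}
Outside any given neighborhood of $K$, the function $H$ is bounded below once $\cN$ is small. The gap above $A\subset\cO$ is $\cG(A)=\{x\in A,\ 0<z<H\}$.

A field $v$ has the same normal component as the body on $z=H$ if and only if $v_z-v_\Gamma\cdot\na H=\dot H$. All $x$-derivatives of $\dot H$ are $O(|\dot q|)$. Let $f(q,x)$ be the value of $\dot H$ when the velocity of the body is $e_3$.

\begin{lemma}\label{avg}
The average $\bar u=H^{-1}\int_0^Hu_\Gamma\,dz$ satisfies $\dv(H\bar u)=-\dot H$, and
$$\|u/\sqrt H\|_{L^2(\cG(\cO))}+\|\bar u\|_{L^2(\cO)}+\|\dot H/\sqrt H\|_{L^2(\cO)}\lesssim\sqrt\cD .$$
\end{lemma}

\begin{proof}
The identity follows by integrating $\dv u=0$ in $z$. Write $|u|_1=|u|+|\na u|$. The first two bounds follow from $|u(x,z)|\lesssim|u(x,0)|+\int_0^H|u|_1dz$ and Lemma \ref{korn}. Differentiating $H\bar u$ and using \eqref{glaeser}, we also get
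\begin{equation}\label{avg2}
|u_\Gamma-\bar u|\lesssim\int_0^H|u|_1dz,\qquad
\int_0^H\na_\Gamma u_\Gamma\,dz=H\na\bar u+O\Big(\sqrt H\int_0^H|u|_1dz\Big).
\end{equation}
Thus $\|\sqrt H\na\bar u\|_{L^2}\lesssim\sqrt\cD$. The last bound follows from $\dot H=-H\dv\bar u-\bar u\cdot\na H$.
\end{proof}

A tangent field $U$ on $\cO$ defines the \emph{plug flow} $\cP U=(U,-z\dv U)$. It is divergence free and tangent to $\Gamma$. On $z=H$ it has the normal component of $e_3$ if and only if $\dv(HU)=-f$. With $b=\beta_S^{-1}+\beta_\Omega^{-1}$, set
\begin{gather*}
\Sigma(U)=2H\big(D(U)+(\dv U)I\big),\qquad \cL U=\cL_HU=bU-\dv\Sigma(U),\\
[U]=|U|+\sqrt H\,|\na U|+H|\na^2U| .
\end{gather*}
Then $|\cL U|\lesssim[U]$. If $U=Q/H$, with $Q$ smooth in $(q,x)$ on all of $\cN\times\overline\cO$, then \eqref{glaeser} gives
\begin{equation}\label{QH}
[U]\lesssim|U|+H^{-1/2},\qquad H|\dot U|+H^2|\na\dot U|\lesssim|\dot q|+|U||\dot H| .
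\end{equation}

Let $\theta\in C_c^\infty(\cO)$, $0\le\theta\le1$, be equal to $1$ on an open set $\cO'\supset K$. We call $\varphi=\varphi_q$ a \emph{plug family} if
\begin{itemize}
\item $(\varphi_q,e_3)\in\cV_q$ is smooth in $(q,X)$ for $q\in\cN\cap\cQ^\circ$;
\item $\varphi=\cP U$ in $\cG(\cO)$ for some $U=U_q$;
\item $\varphi$ and its first derivatives in $(q,X)$ are uniformly bounded outside $\cG(\cO')$.
\end{itemize}

\begin{lemma}\label{red}
For a plug family, set $m=1+\|\sqrt H[U]\|_{L^2(\cO)}$ and $Y(x)=(u_S)_\Gamma(x,H(x))$. Then $\|\varphi\|_{L^2}\lesssim m$, and
\begin{gather}
\Big|\int_Fu\otimes u:\na\varphi\Big|\lesssim\Big(1+\sup_{\cO'}H\big(|U|+|\na U|+H|\na^2U|\big)\Big)\cD,\label{conv}\\
\Big|\int_Fu\cdot\dot\varphi\Big|\lesssim\sqrt\cD\,\big(|\dot q|+\|H\dot U\|_{L^2(\cO)}+\|H^2\na\dot U\|_{L^2(\cO)}\big),\label{dt}\\
a(u,\varphi)=\int\theta\,\bar u\cdot\cL U-\frac1{\beta_S}\int\theta\,Y\cdot U+O(m\sqrt\cD).\label{visc}
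\end{gather}
\end{lemma}

\begin{proof}
Outside $\cG(\cO')$, Lemma \ref{korn} suffices. In the gap,
$$|\varphi|\lesssim[U],\qquad|\na\varphi|\lesssim|U|+|\na U|+H|\na^2U|\lesssim[U]/\sqrt H,\qquad|\dot\varphi|\lesssim|\dot U|+H|\na\dot U| .$$
With the bound on $u/\sqrt H$, this gives the first three claims.

For \eqref{visc}, we may insert $\theta$ in the integrals defining $a$. We may also discard any term bounded by
$$\int_{\cG(\cO)}\big(|u|_1+|u|/\sqrt H\big)[U]\lesssim m\sqrt\cD .$$
Replacing the Euclidean metric by the product metric changes $D(v)$ by $O(|v|+z|\na v|)$, so it produces such a term. For the product metric, $D(\varphi)$ has diagonal blocks $D(U)$ and $-\dv U$, and its other entries are $O(H|\na^2U|)$. Since $\pa_zu_z=-\dv_\Gamma u_\Gamma$, the volume integrand reduces to $\na_\Gamma u_\Gamma:\Sigma(U)/H$. By \eqref{avg2}, its integral reduces to $\int\theta\,\na\bar u:\Sigma(U)$. We integrate this by parts; the term containing $\na\theta$ is $O(\sqrt\cD)$.

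By \eqref{avg2} again, the term on $\Gamma$ reduces to $\beta_\Omega^{-1}\int\theta\,\bar u\cdot U$. On $z=H$, both $u-u_S$ and $\varphi-e_3$ are tangent to the graph. By \eqref{glaeser}, their scalar product times the area element is
$$\big((u_\Gamma-Y)\cdot U+O(|u-u_S|(1+H|U|))\big)\,d\sigma .$$
Replacing $u_\Gamma$ by $\bar u$ once more gives \eqref{visc}.
\end{proof}

\subsection{Construction of the test function}

\begin{proposition}\label{test}
If $q_*$ is regular, there are a plug family and smooth functions $\pi(q,x)$ and $G(q)$, defined for $q\in\cN\cap\cQ^\circ$, such that $G$ is bounded, $\pi$ is bounded on $\supp\na\theta$, and
\begin{gather}
[U]\lesssim H^{-1/2},\qquad \|H\dot U\|_{L^2}+\|H^2\na\dot U\|_{L^2}\lesssim|\dot q|+\|\dot H/\sqrt H\|_{L^2},\label{P1}\\
\Big|\int\theta\,Y\cdot U\Big|\lesssim\|Y\|_{C^1},\qquad \Big|\int\theta\pi\dot H-\dot G\Big|\lesssim|\dot q|,\label{P2}\\
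\|\cL U+H\na\pi\|_{L^2(\cO)}\lesssim1 .\label{P3}
\end{gather}
\end{proposition}

The proof occupies this subsection. On $K$, the Hessian of $H(q_*,\cdot)$ is nonnegative and equals the difference of the second fundamental forms. By R1, we may therefore assume $\Delta H\ge c>0$ on $\cO$. The Morse lemma with parameters gives, near each point of $K$, coordinates $(s,y)$ depending smoothly on $q$, in which
\begin{equation}\label{morse}
H=s^2+\gamma(y),\qquad |s|,|y|\le2\ell .
\end{equation}
The function $\gamma=\gamma_q$ is positive for $q\in\cQ^\circ$ and bounded in every $C^k$. We call $\{|s|,|y|<\ell\}$ the inner chart. Finitely many inner charts cover $K$. In particular $\int_\cO|\ln H|\lesssim1$.

\paragraph{Step 1: the flux.}
Let $\alpha=-f/\Delta H$, so that $\dv(\alpha\na H)=-f+\na\alpha\cdot\na H$. Take a partition of unity $(\theta_i)$ near $K$, subordinate to the inner charts. Fix a smooth $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Writing $d\sigma=J\,ds\,dy$ in each chart, set
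$$Q_1=-\sum_i\kappa(|s|/\ell)\,J^{-1}\Big(\int_0^s\theta_i\,\na\alpha\cdot\na H\,J\,ds'\Big)\pa_s,\qquad Q=\alpha\na H+Q_1 .$$
Derivatives of $\kappa$ contribute only where $H\ge\ell^2$. After shrinking $\cO$, we thus have $\dv Q=-f$. Since $|s|\le\sqrt H$ and $H$ increases with $|s|$, \eqref{glaeser} gives $|Q_1|\lesssim H$ and $|\na Q_1|\lesssim\sqrt H$. Hence
\begin{equation}\label{U0}
U^0:=Q/H=\alpha\na\ln H+Q_1/H,\qquad [Q_1/H]\lesssim1 .
\end{equation}
By \eqref{QH}, $U^0$ satisfies \eqref{P1}. It satisfies the first bound in \eqref{P2}, by an integration by parts and $\int|\ln H|\lesssim1$.

\paragraph{Step 2: extension to the fluid domain.}
Take $\chi_0\in C_c^\infty(\cO)$ equal to $1$ near $K$. View it as a function on the gap, extended by $0$ to $F_q$. Let $\omega$ be a smooth function of $\operatorname{dist}(\cdot,S_q)$, equal to $1$ near $S_q$ and to $0$ on $\Gamma\cap\supp(1-\chi_0)$. The field
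$$\widetilde\varphi=\chi_0\,\cP U^0+(1-\chi_0)\,\omega e_3$$
has the required normal components. Its divergence $d$ has mean zero, vanishes near $K$, and is bounded with all its derivatives in $(q,X)$.

Near $\supp d$, the surfaces $\Gamma$ and $\pa S_q$ are uniformly apart. In volume-preserving collar coordinates for each of them, subtract the field $\kappa(z/\eta)(\int_0^zd\,dz')\,\pa_z$, with $\eta$ small. This preserves the boundary values. For $\cN$ small, the remaining divergence is supported in a fixed compact subset of $F_{q_*}$. By R2, this set lies in a smooth connected domain $\mathcal U\Subset F_{q_*}$, and we may assume $\mathcal U\Subset F_q$.

We remove this divergence with Bogovskii's operator. This is a linear right inverse of $\dv$, mapping mean-zero functions in $C_c^\infty(\mathcal U)$ to fields in $C_c^\infty(\mathcal U)$, and bounded from $H^k$ to $H^{k+1}$ for each $k$ \cite[Section III.3]{Ga}. All corrections vanish near $K$. After shrinking $\cO$, we obtain a plug family $\varphi^0$ with $U=U^0$. We now fix $\theta$ and $\cO'$, and choose new charts \eqref{morse} inside $\cO'$.

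\paragraph{Step 3: the pressure.}
Direct differentiation gives
\begin{gather*}
\Sigma(\na\ln H)=2\na^2H-2\frac{\na H\otimes\na H}H+2\Big(\Delta H-\frac{|\na H|^2}H\Big)I,\\
\cL(\na\ln H)=(b+2\Delta H)\frac{\na H}H+6\frac{\na^2H\,\na H}H-4\frac{|\na H|^2\na H}{H^2}+O(1).
\end{gather*}
Set
$$\pi^0=\alpha\Big(\frac{b+4\Delta H}H-2\frac{|\na H|^2}{H^2}\Big),\qquad Z=\frac{\Delta H\,\na H-\na^2H\,\na H}H .$$
Terms in which a derivative falls on $\alpha$ are bounded. Hence, by \eqref{U0},
\begin{equation}\label{res0}
\cL U^0+H\na\pi^0=-2\alpha Z+O(1).
\end{equation}
Since $|\na H|^2/H^2=\Delta H/H-\Delta\ln H$, we also have
$$\int\theta\pi^0\dot H=\int\theta\alpha(b+2\Delta H)\frac{\dot H}H+2\int\Delta(\theta\alpha\dot H)\ln H=\dot G^0+O(|\dot q|),$$
where $G^0=\int\theta\alpha(b+2\Delta H)\ln H$ is bounded. So only \eqref{P3} remains, and the obstacle is that $Z$ need not be bounded in $L^2$.

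\paragraph{Step 4: correctors.}
Let $x_j\in\cO$ be a local minimum of $H$ with positive definite Hessian $A_j$. In normal coordinates $\xi$ centered at $x_j$, set
$$h_j=H(x_j),\quad\eps_j=\det A_j,\quad P_j=\tfrac12A_j\xi\cdot\xi,\quad\tau_j=c_0\eps_j^N,\quad B_j=\{P_j<2\tau_j\}.$$
The integer $N\ge3$ is chosen in Appendix \ref{a3}, and then $c_0>0$ is taken small. Call $x_j$ \emph{deep} if $h_j<2\tau_j$. Sums and unions below run over the deep minima.

The eigenvalues of $A_j$ are comparable to $1$ and $\eps_j$, so $\eps_j|\xi|^2\lesssim P_j$. Thus $B_j$ has radius $O(\sqrt{c_0}\,\eps_j)$, while no other critical point lies within distance $c\eps_j$ of $x_j$. For small $c_0$, the sets $B_j$ are therefore disjoint. They lie in the union of the inner charts, since $H\lesssim c_0$ on them. For each $q\in\cQ^\circ$ there are finitely many, because $2c_0\eps_j^N>\inf H>0$.

\begin{lemma}\label{count}
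One has $\sum_j\sqrt{\eps_j}\lesssim1$ and $\int_{\cO\setminus\bigcup B_j}|Z|^2\lesssim1$.
\end{lemma}

Near $x_j$, the field $Z$ is close to $\eps_j\xi/P_j$. The next lemma solves the corresponding problem in the plane.

\begin{lemma}\label{model}
Let $A$ be a positive definite $2\times2$ matrix with $c\le\tr A\le C$. Set $\eps=\det A$, $P=\frac12A\xi\cdot\xi$ and $Z_P=\eps\xi/P$. There are smooth functions $\psi$ and $p$ on $\R^2\setminus\{0\}$, homogeneous of degrees $2$ and $-2$, such that
\begin{equation}\label{modeleq}
\cL_P(\na^\perp\psi/P)+P\na p=Z_P .
\end{equation}
They depend smoothly on $A$, equivariantly under rotations. Uniformly in $A$ and $t>0$, the function
$$w=\sum_{k\le3}P^{(k-3)/2}|\na^k\psi|+\sqrt P\,|p|+P|\na p|+|Z_P|$$
satisfies $w\lesssim P^{-1/2}$ and $\int_{t<P<2t}w^2\lesssim\sqrt\eps$. Moreover, for an absolute constant $\nu\ge0$,
\begin{equation}\label{dA}
|\na^k\pa_A\psi|\lesssim\eps^{-\nu}P^{1-k/2}\quad(k\le2),\qquad|\pa_Ap|\lesssim\eps^{-\nu}P^{-1}.
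\end{equation}
\end{lemma}

Let $\psi_j,p_j$ correspond to $A_j$, and define
$$\chi_j=\kappa(P_j/\tau_j)\big(1-\kappa(P_j/h_j)\big),\qquad V_j=2\alpha(x_j)\frac{\na^\perp(\chi_j\psi_j)}H,\qquad\pi_j=2\alpha(x_j)\chi_jp_j .$$
Here $\na^\perp$ is the rotated gradient on $\Gamma$, so $\dv(HV_j)=0$. Note that $\chi_j\equiv0$ when $h_j\ge2\tau_j$.

\begin{lemma}\label{corr}
There is a smooth function $G_j(q)$, vanishing when $h_j\ge2\tau_j$, such that
\begin{gather}
[V_j]\lesssim H^{-1/2},\qquad\|V_j\|_{L^1}+|G_j|\lesssim\sqrt{\eps_j},\label{C1}\\
\int_{B_j}|\cL V_j+H\na\pi_j-2\alpha Z|^2\lesssim\sqrt{\eps_j},\label{C2}\\
\|H\dot V_j\|_{L^2}^2+\|H^2\na\dot V_j\|_{L^2}^2\lesssim\sqrt{\eps_j}\,|\dot q|^2+\|\dot H/\sqrt H\|^2_{L^2(B_j)},\label{C3}\\
\Big|\int\pi_j\dot H-\dot G_j\Big|\lesssim\sqrt{\eps_j}\,|\dot q| .\label{C4}
\end{gather}
\end{lemma}

These three lemmas are proved in Appendix \ref{app}. Now set
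$$\varphi=\varphi^0+\sum_j\cP V_j,\qquad\pi=\pi^0+\sum_j\pi_j,\qquad G=G^0+\sum_jG_j .$$
Each $\cP V_j$ is supported in $\cG(\cO')$ and tangent to both boundaries. Locally in $\cN\cap\cQ^\circ$, the sums involve finitely many nondegenerate minima. These move smoothly with $q$, and a term vanishes identically when its minimum ceases to be deep. So the sums are smooth, and $\varphi$ is a plug family. Since the $B_j$ are disjoint, \eqref{P1}--\eqref{P3} follow from Steps 1 and 3 and Lemmas \ref{count} and \ref{corr}. This proves Proposition \ref{test}.

\subsection{Conclusion of the proof of Theorem \ref{thm1}}

Let $q_*$ be a regular configuration with contact, and suppose that $q(t)\in\cN$ on an interval $I$. By \eqref{P1}, $m\lesssim1$. Lemmas \ref{korn}, \ref{avg} and \ref{red} then give $|\Pi|\lesssim\sqrt\cD$, and show that the integral on the right of \eqref{mom} is $O(\cD)$. As $\|Y\|_{C^1}\lesssim|\dot q|\lesssim\sqrt\cD$, we deduce from \eqref{visc}, \eqref{P2}, \eqref{P3} and $\dv(H\bar u)=-\dot H$ that
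$$a(u,\varphi)=-\int\theta H\bar u\cdot\na\pi+O(\sqrt\cD)=-\int\theta\pi\dot H+O(\sqrt\cD)=-\dot G+O(\sqrt\cD).$$
Therefore
\begin{equation}\label{key}
\frac d{dt}(\Pi-\mu G)=-g(\rho_S-\rho_F)|S_0|+O(\sqrt\cD+\cD),\qquad|\Pi-\mu G|\lesssim1+\sqrt\cD .
\end{equation}
If $q_*$ has no contact, \eqref{key} holds with $G=0$ and $\varphi=\curl(\omega\,e_3\times X/2)$, where $\omega\in C_c^\infty(\Omega)$ equals $1$ near $\overline{S_{q_*}}$.

Suppose $|I|\ge2$. Test \eqref{key} with $\zeta\in C_c^\infty(I)$ such that $0\le\zeta\le1$, $|\zeta'|\le2$, and $\zeta=1$ except within distance $1$ of the ends of $I$. Since $\rho_S\neq\rho_F$, Young's inequality gives
\begin{equation}\label{len}
|I|\le C_1\Big(1+\int_I\cD\Big),
\end{equation}
with $C_1$ independent of the solution.

Choose a neighborhood $\cN'\Subset\cN$ of $q_*$, and let $L=2C_1+2$. Suppose $q(t_0)\in\cN'$ and $t_0+L<T$. If $q$ stays in $\cN$ on $[t_0,t_0+L]$, then \eqref{len} gives $\int_{t_0}^{t_0+L}\cD\ge1$. Otherwise $c\le\int_{t_0}^{t_0+L}|\dot q|\lesssim(L\int_{t_0}^{t_0+L}\cD)^{1/2}$. In both cases
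$$\int_{t_0}^{t_0+L}\cD\ge\eta,$$
with $\eta>0$ independent of the solution. By \eqref{energy}, this cannot happen along a sequence $t_0\to\infty$, which proves (ii). For (i), cover $\cK$ by finitely many sets $\cN'$, and take the largest $L$ and the smallest $\eta$. Every interval of length $L$ in $[0,T)$ then dissipates at least $\eta$, and \eqref{energy} bounds $T$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
We show that all configurations are regular, and apply Theorem \ref{thm1}(i) with $\cK=\cQ$.

First, R2 holds whenever $K_q$ is finite. Indeed, every component of $F_q$ is adjacent to a point of the connected set $\pa S_q\setminus K_q$, and the adjacent component is locally constant on that set. In case (a), all contact points are nondegenerate zeros of $H$, so R1 holds and $K_q$ is finite.

For (b), suppose $q$ is singular. If R1 fails at a point, the $3$-jet of $H\ge0$ vanishes there, which makes $10$ conditions. Otherwise $K_q$ is infinite. At an accumulation point, \eqref{morse} holds with $\gamma$ vanishing to infinite order. So $H$, $\na H$ and $\gamma'',\dots,\gamma^{(7)}$ vanish there, which makes $9$ independent conditions on the $7$-jet of $\Gamma$. As $q$ ranges over a six-dimensional group, the jets concerned form a set of codimension at least $3>\dim\Gamma$. By Thom's transversality theorem, a residual set of embeddings avoids it.
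\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s4}

If the contact set $K$ of $S_*$ is one non-osculating point, the positions $S_*+he_3$, $0\le h\le h_M$, are regular. Then $T<\infty$ by Theorem \ref{thm1}(i).

Otherwise $K$ contains a parallel circle or an osculating pole. Indeed, the upper pole cannot be a contact point, since the body can be raised. Suppose that $T<\infty$, so that $h(t)\to0$ as $t\to T$. We use Section \ref{s31} for the family $S_*+he_3$, $0<h\le h_0$, with $h_0$ small and with rotation-invariant $\cO$ and cut-offs. We have $\dot H=\dot hf$ and $|\dot h|\lesssim\sqrt\cD$. Let $r$ be the distance to the axis and $\vartheta$ the azimuth.

\paragraph{The test function.}
Let $r_S(x)$ be the value of $r$ at the point $(x,H(x))$. In the gap, the function $\Theta=zr_S^2/(Hr^2)$ is smooth, also on the axis. It equals $0$ on $\Gamma$ and $1$ on $z=H$. With $\chi_0$ and $\omega$ as in Step 2, set
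$$\varphi=\curl\Big(\big(\chi_0\Theta+(1-\chi_0)\omega\big)\,\frac{e_3\times X}2\Big).$$
Then $(\varphi,e_3)\in\cV_q$. Where $\chi_0=1$, the potential corresponds to the one-form $z\,(r_S^2/2H)\,d\vartheta$. So, after shrinking $\cO$, we have a plug family with $U=Q/H$. The field $Q$ is meridional and smooth up to $h=0$, with $|Q|\approx r$ and $|\pa_hQ|\lesssim r$. Set
$$M(h)=\int\theta\,\frac{|Q|^2}H .$$
Near a contact circle, $H\lesssim h+d^2$, where $d$ is the distance to the circle. Near an osculating pole, $H\lesssim h+r^4$. In both cases
\begin{equation}\label{Mlog}
M(h)\gtrsim|\ln h| .
\end{equation}
By \eqref{QH}, $m^2\lesssim1+M$.

\paragraph{The drag.}
The field $u-\dot h\varphi$ is divergence free and tangent to $\pa F(t)$. The gap above any parallel circle in $\cO$ separates $F(t)$, so the flux through it is zero. Hence the angular mean of the meridional part of $\bar u$ is $\dot hU$. It follows that $|\dot h|\,\|U\|_{L^2}\lesssim\sqrt\cD$, and that
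$$\int\theta\,\bar u\cdot\cL U=\dot h\,R(h),\qquad R(h):=\int\theta\,U\cdot\cL U\ge b\int\theta|U|^2-C .$$
Since $|M'(h)|\lesssim\int\theta|U|^2$, the function $W(h)=\int_h^{h_0}R$ satisfies
\begin{equation}\label{WM}
W\ge cM-C .
\end{equation}

\paragraph{The remainders.}
By \eqref{QH} and \eqref{dt}, $\int u\cdot\dot\varphi=O(\cD)$. The angular mean of the meridional component of $Y$ is $O(r\|Y\|_{C^1})$, so $|\int\theta\,Y\cdot U|\lesssim M\sqrt\cD$. The supremum in \eqref{conv} is at most $C(1+\sup\theta r|\na H|/H)$. Along a meridian parametrized by arclength, $\theta rH'/H$ vanishes at both ends, and
$$(\theta rH'/H)'\le C+\theta r\,|\Delta H|/H .$$
Thus $\sup\theta r|\na H|/H\lesssim1+\int\theta|\Delta H|/H$. We claim that the last integral is $O(1+M)$. This is clear away from the lower pole, and also near it if it is not a contact point. If it is a contact point, then $H\gtrsim h$ near it. In the osculating case, $|\Delta H|\lesssim r^2+h\lesssim r^2+H$, which proves the claim. In the other case, $H\gtrsim h+r^2$, so the pole contributes $O(|\ln h|)$, and \eqref{Mlog} applies.

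\paragraph{Conclusion.}
Inserting these bounds into \eqref{mom}, we obtain on some interval $(t_1,T)$
$$\Big|\frac d{dt}\big(\mu W(h)-\Pi\big)\Big|\lesssim(1+\cD)(1+M).$$
By \eqref{energy}, $|\Pi|\lesssim(1+M)^{1/2}$. So \eqref{WM} shows that $\mu W-\Pi+C\ge c(1+M)$ for a large constant $C$. Since $1+\cD\in L^1(t_1,T)$, Gronwall's lemma bounds $M(h(t))$ up to time $T$. This contradicts \eqref{Mlog}. \qed

\appendix
\section{Estimates on the correctors}\label{app}

\subsection{Proof of Lemma \ref{count}}

Outside the inner charts, $Z$ is bounded and there is no deep minimum. Consider one chart \eqref{morse}, and let $I=[-\ell,\ell]$. The nondegenerate minima of $H$ are the points $(0,y_j)$ with $\gamma'(y_j)=0<\gamma''(y_j)$, and $\eps_j\approx\gamma''(y_j)$.

For dyadic $\lambda\lesssim1$, let $E_\lambda=\{y\in I:\lambda\le|\gamma''|<2\lambda\}$. Let $\mathcal J_\lambda$ be the set of components of $\{|y|<2\ell:|\gamma''|>\lambda/2\}$ that meet $E_\lambda$. Apart from at most two, each such component contains a zero of $\gamma'''$, and $\gamma''$ oscillates on it by at least $\lambda/2$. If an interval of length $d$ contains two of these, then $|\gamma'''|\lesssim d^2$ on it, so $\lambda\lesssim d^3$. Hence
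\begin{equation}\label{card}
\#\mathcal J_\lambda\lesssim\lambda^{-1/3}.
\end{equation}
Each component contains at most one critical point of $\gamma$. Summing over the charts, we get $\sum_j\sqrt{\eps_j}\lesssim\sum_\lambda\lambda^{1/2-1/3}\lesssim1$.

Next, $H|Z|=|\na^2H\,\na^\perp H|$. In the chart, $\na^2H=\operatorname{diag}(2,\gamma'')+O(|\na H|)$, and $\na^\perp H$ is a bounded multiple of $\gamma'\pa_s-2s\pa_y$. Therefore
\begin{equation}\label{Zb}
|Z|\lesssim1+\frac{|\gamma'|+|s||\gamma''|}{\gamma+s^2}.
\end{equation}
The set $B_j$ contains $\{|s|<r_j,\ y\in I_j\}$, where $I_j=(y_j-r_j,y_j+r_j)$ and $r_j=c\eps_j^{N/2}$ with $c$ small. On $I_j$ we have $\gamma''\approx\eps_j$ and $|\gamma'|\lesssim\eps_jr_j$. So the fraction in \eqref{Zb} contributes $O(\eps_j^2)$ to $\int|Z|^2$ over $\{|s|\ge r_j,\ y\in I_j\}$. Integrating in $s$ for the other values of $y$, we are left with
$$\int_{I^*}\big(\gamma'^2\gamma^{-3/2}+|\gamma''|\gamma^{-1/2}\big)\,dy,\qquad I^*=I\setminus\bigcup I_j .$$
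Now $\gamma'^2\gamma^{-3/2}=2\gamma''\gamma^{-1/2}-2(\gamma'\gamma^{-1/2})'$. The quantity $\gamma'\gamma^{-1/2}$ is $O(1)$ at $\pm\ell$, by \eqref{glaeser}, and $O(\sqrt{\eps_j})$ at $y_j\pm r_j$. It is thus enough to bound $\int_{I^*}|\gamma''|\gamma^{-1/2}$. We claim that, for $J\in\mathcal J_\lambda$,
\begin{equation}\label{claim}
\int_{J\cap E_\lambda\cap I^*}\gamma^{-1/2}\lesssim\lambda^{-1/2}(1+|\ln\lambda|).
\end{equation}
By \eqref{card}, the integral is then at most $C\sum_\lambda\lambda^{1/6}(1+|\ln\lambda|)\lesssim1$.

If $\gamma''<0$ on $J=(y_-,y_+)$, then $\gamma\ge\frac\lambda4(y-y_-)(y_+-y)$, and \eqref{claim} follows. If $\gamma''>0$, let $y_*$ minimize $\gamma$ on $\overline J$. Then $\gamma(y)\ge\gamma(y_*)+\frac\lambda4(y-y_*)^2$. It suffices to show in addition that $\gamma(y)\gtrsim\lambda^{N+1}$ for $y\in J\cap E_\lambda\cap I^*$. This is clear if $|y-y_*|\ge c\lambda$. Otherwise, for $c$ small, $y_*$ is interior to $J$ and is a nondegenerate minimum with $\gamma''(y_*)\approx\lambda$. If it is deep, then $|y-y_*|\gtrsim\lambda^{N/2}$, since $y\in I^*$. If it is not, then $\gamma(y_*)\gtrsim\lambda^N$. Either way the lower bound holds. \qed

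\subsection{Proof of Lemma \ref{model}}

Take $A=\operatorname{diag}(\lambda_1,\lambda_2)$ with $\lambda_1\ge\lambda_2$, so that $\lambda_1\approx1$. For $\phi$ homogeneous of degree $-2$, set $\langle\phi\rangle=\int_{1<P<2}\phi$. This equals the integral over any shell $\{t<P<2t\}$. By scaling, $\langle\dv X\rangle=0$ for every field $X$ homogeneous of degree $-1$. The set $\{1<P<2\}$ has area $2\pi/\sqrt\eps$, and $|Z_P|^2\lesssim\eps/P$. So $\langle|Z_P|^2\rangle\lesssim\sqrt\eps$.

\paragraph{Existence.}
Consider functions $\psi=|\xi|^2\hat\psi(\xi/|\xi|)$ with $\hat\psi\in H^2(\mathbb S^1)$, and write $V=\na^\perp\psi/P$. Define
$$B(\psi,\tilde\psi)=\big\langle bV\cdot\tilde V+2P\big(D(V):D(\tilde V)+\dv V\dv\tilde V\big)\big\rangle .$$
Taking $X=P(V\cdot\na V-V\dv V)$ gives $\langle P\,\na V:\na V^T\rangle\ge-C\langle\sqrt P\,|V||\na V|\rangle$. Hence, uniformly in $A$,
$$\langle|V|^2+P|\na V|^2\rangle\lesssim B(\psi,\psi).$$
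The Lax--Milgram theorem gives a unique $\psi$ with $B(\psi,\tilde\psi)=\langle Z_P\cdot\tilde V\rangle$ for all $\tilde\psi$, and $\langle|V|^2\rangle\lesssim\sqrt\eps$. Integrating by parts, we find
\begin{equation}\label{ell}
\curl\big((Z_P-\cL_PV)/P\big)=0\quad\text{in }\R^2\setminus\{0\}.
\end{equation}
This equation is elliptic, with principal part $\Delta^2\psi/P$, so $\psi$ is smooth. The field $(Z_P-\cL_PV)/P$ is curl free and homogeneous of degree $-3$. It is therefore the gradient of $p=-\xi\cdot(Z_P-\cL_PV)/(2P)$, which gives \eqref{modeleq}.

\paragraph{Uniform bounds.}
By uniqueness, $\psi$ is odd in $\xi_1$. The identity $\langle\pa_1(\psi^2/(\xi_1P^2))\rangle=0$ then yields
$$2\lambda_1\Big\langle\frac{\psi^2}{P^3}\Big\rangle=\Big\langle\frac{2\psi\,\pa_1\psi}{\xi_1P^2}-\frac{\psi^2}{\xi_1^2P^2}\Big\rangle\le\Big\langle\frac{|\pa_1\psi|^2}{P^2}\Big\rangle\lesssim\sqrt\eps .$$
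Cover $\{1\le P\le2\}$, with bounded overlap, by $O(\eps^{-1/2})$ balls of a small fixed radius. On the doubled balls, the coefficients of \eqref{ell} are uniformly elliptic and uniformly smooth, and all derivatives of $Z_P$ are $O(\sqrt\eps)$. Interior estimates give $\langle P^{k-3}|\na^k\psi|^2\rangle\lesssim\sqrt\eps$ for every $k$. Equation \eqref{modeleq} then gives $\langle P^2|\na p|^2\rangle\lesssim\sqrt\eps$. From $\langle\dv(p^2P\na P)\rangle=0$ we deduce
$$\tr A\,\langle Pp^2\rangle=-\langle p^2|\na P|^2+2pP\,\na p\cdot\na P\rangle\le\langle P^2|\na p|^2\rangle .$$
Thus $\langle w^2\rangle\lesssim\sqrt\eps$. The pointwise bound on $w$ follows from Sobolev's inequality on the same balls, \eqref{modeleq} and homogeneity.

\paragraph{Dependence on $A$.}
On the unit circle, $\eps\lesssim P\lesssim1$. So $\hat\psi$ solves a variational problem on $H^2(\mathbb S^1)$ whose coercivity constant is at least a fixed power of $\eps$. The coefficients and the data are smooth in $A$ and in the angle, and each of their derivatives is bounded by a fixed power of $1/\eps$. Differentiating the problem in $A$ bounds $\pa_A\hat\psi$ in $H^2$ by such a power. Equation \eqref{ell} is a fourth-order ordinary differential equation for $\hat\psi$ with leading coefficient $1/P$, and it gives the same type of bound for higher derivatives. With the formula for $p$, this proves \eqref{dA}. \qed

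\subsection{Proof of Lemma \ref{corr}}\label{a3}

We drop the index $j$ on $h,A,\eps,P,\tau,\chi,\psi,p$. Set $\nu'=\nu+3$, and choose an integer $N\ge2\nu'+1$. We shall use
$$|\xi|^2\lesssim P/\eps,\qquad|B_j|\lesssim\eps^{N-1/2},\qquad\int_{B_j}P^{-1/2}\lesssim\eps^{(N-1)/2}.$$
On $B_j$, we have $H=h+P+O(|\xi|^3)$ and $|\xi|^3\lesssim\sqrt{c_0}\,P$. So $H\approx h+P$ for small $c_0$. On $\supp\chi\subset\{h\le P\le2\tau\}$, we thus have $H\approx P$ and $|\na^k\chi|\lesssim P^{-k/2}$. This gives $[V_j]\lesssim w\lesssim H^{-1/2}$ and the bound on $\|V_j\|_{L^1}$.

\paragraph{The residual.}
On $\{h\le P\le2\tau\}$, set $\delta=h/P+\eps^{-3/2}P^{1/2}\lesssim1$. Taylor's formula gives $|\na^k(H-P)|\lesssim\delta P^{1-k/2}$ for $k\le3$. The derivatives of order $k\le3$ of the difference between the metric of $\Gamma$ and the flat metric are $O(\delta P^{-k/2})$. Let $\mathbf 1$ be the indicator function of $\{h\le P\le2h\}\cup\{\tau\le P\le2\tau\}$. By \eqref{modeleq} and the definition of $w$,
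$$\cL V_j+H\na\pi_j=2\alpha(x_j)Z_P+O\big((\delta+\mathbf 1)w\big).$$
On the other hand, $(\tr A-A)A=\eps I$, so $HZ=\eps\xi+O(|\xi|^2)$ on $B_j$. On $\{h\le P\le2\tau\}$, this gives
$$\alpha Z=\alpha(x_j)Z_P+O(\delta w+\eps^{-1}).$$
Summing over dyadic shells $P\approx t$ between $h$ and $2\tau$, we get
$$\int(\delta+\mathbf 1)^2w^2\lesssim\sqrt\eps\,\Big(1+\sum_t\big(h^2/t^2+\eps^{-3}t\big)\Big)\lesssim\sqrt\eps .$$
On $\{P<h\}$, which has area $O(h/\sqrt\eps)$, the corrector vanishes and $|Z|\lesssim\sqrt{\eps/h}+\eps^{-1}$. Since $\eps^{-2}|B_j|\lesssim\sqrt\eps$, estimate \eqref{C2} follows.

\paragraph{Time derivatives.}
From $\na H(x_j)=0$ we get
$$|\dot x_j|+|\dot A|\lesssim|\dot q|/\eps,\qquad\dot h=\dot H(x_j)=\dot H(x)+O(|\xi||\dot q|).$$
Differentiate $\Psi=2\alpha(x_j)\chi\psi$ at a fixed point of $\Gamma$. By Lemma \ref{model}, a derivative falling on $x_j$, $\xi$, $A$ or $\tau$ costs at most a factor $\eps^{-\nu'}P^{-1/2}|\dot q|$. A derivative falling on $h$ occurs only where $P\approx h$, and costs a factor $|\dot h|/P$. Hence
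$$|\na^k\dot\Psi|\lesssim P^{1-k/2}\big(\eps^{-\nu'}P^{-1/2}|\dot q|+|\dot H|/P\big),\qquad k=1,2 .$$
As $V_j=\na^\perp\Psi/H$, it follows that
$$H|\dot V_j|+H^2|\na\dot V_j|\lesssim\eps^{-\nu'}|\dot q|+|\dot H|/\sqrt H .$$
This gives \eqref{C3}, by the choice of $N$.

\paragraph{Work of the pressure.}
Replacing $\dot H$ by $\dot h$ and $d\sigma$ by $d\xi$ in $\int\pi_j\dot H$ costs at most $C|\dot q|\int_{B_j}|p||\xi|\lesssim\eps^{N/2-1}|\dot q|$. By homogeneity,
$$\int\chi p\,d\xi=\bar p\,\Lambda(h/\tau),\qquad\bar p=\frac12\int_{\mathbb S^1}p,\qquad\Lambda(\eta)=\int_0^\infty\kappa(t)\big(1-\kappa(t/\eta)\big)\frac{dt}t .$$
The function $\Lambda$ is smooth on $(0,\infty)$, vanishes for $\eta\ge2$, and is $O(1+|\ln\eta|)$. Define
$$G_j=-2\alpha(x_j)\,\bar p\,\tau\int_{h/\tau}^2\Lambda(\eta)\,d\eta .$$
Both this integral and $\eta\Lambda(\eta)$ are bounded. Also $|\bar p|\lesssim\eps^{-1/2}$ and $|\pa_A\bar p|\lesssim\eps^{-\nu-1}$. Therefore $|G_j|\lesssim\eps^{N-1/2}$, and
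$$\dot G_j=2\alpha(x_j)\,\bar p\,\Lambda(h/\tau)\,\dot h+O(\eps^{N-\nu'}|\dot q|).$$
This completes the proof of \eqref{C1} and \eqref{C4}. \qed

\end{document}
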